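\documentclass{amsart}
\usepackage{amssymb}
\usepackage{geometry}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator*{\osc}{osc}
\allowdisplaybreaks

\begin{document}
\title[Hilbert's nineteenth problem]{Hilbert's nineteenth problem and smoothness of solutions to infinitely degenerate elliptic equations}
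\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that if a system $\nabla_A$ of smooth vector fields satisfies Morimoto's superlogarithmic estimate, or only a weaker estimate involving cutoff functions, then every weak solution of
\[
-\dv_A a(x,u,\nabla_Au)=b(x,u,\nabla_Au)
\]
is $C^\infty$, provided $a,b$ are smooth with linear growth and $a$ is uniformly elliptic in its last argument. In particular, minimizers of $\int F(\nabla_Au)$ are smooth when $F$ is smooth with Hessian comparable to the identity. This solves the $C^\infty$ form of Hilbert's nineteenth problem in these infinitely degenerate geometries. We assume no bracket condition, doubling or diagonal structure, and no boundedness or continuity of the solution.

As an application we obtain necessary and sufficient conditions when $\nabla_A=(\partial_1,\dots,\partial_{n-1},f\partial_n)$. In the plane, all weak solutions are smooth exactly when $f$ vanishes on no horizontal segment. For $n\ge3$ and $f$ increasing in $|x_1|$, they are smooth exactly when $r\ln f(r)\to0$. Thus the linear theorems of Fedi\u{\i} and of Kusuoka and Stroock hold for weak solutions of nonlinear equations, with no loss in the degeneracy.
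\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

The subject of this paper is the interior regularity of weak solutions to quasilinear equations
\begin{equation}\label{eq}
-\dv_A a(x,u,\nabla_Au)=b(x,u,\nabla_Au),\qquad x\in\Omega\subset\R^n,
\end{equation}
whose ellipticity may degenerate to infinite order. Here $X_1,\dots,X_m$ are smooth real vector fields in the open set $\Omega$, the $m\times n$ matrix $X(x)$ has them as rows, and
\[
A=X^{\mathrm{tr}}X,\qquad \nabla_A=X(x)\nabla,\qquad \dv_A=\dv\big(X(x)^{\mathrm{tr}}\,\cdot\,\big).
\]
The functions $a(x,z,\xi)\in\R^m$ and $b(x,z,\xi)\in\R$ are always $C^\infty$ on $\Omega\times\R\times\R^m$. Our basic assumptions are ellipticity relative to the vector fields,
\begin{equation}\label{ell}
\eta\cdot(\partial_\xi a)\eta\ge\lambda|\eta|^2\quad(\eta\in\R^m),\qquad |\partial_\xi a|\le\Lambda,
\end{equation}
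with $0<\lambda\le\Lambda<\infty$, and the linear growth conditions
\begin{equation}\label{lin}
|a|+|\partial_xa|+|b|+|\partial_xb|\le\Lambda(1+|z|+|\xi|),\qquad
|\partial_za|+|\partial_zb|+|\partial_\xi b|\le\Lambda .
\end{equation}
A \emph{weak solution} is a function $u\in L^2_\loc$ with distributional $A$-gradient in $L^2_\loc$ that satisfies \eqref{eq} in the sense of distributions. We call $X$ \emph{nonlinearly hypoelliptic} in $\Omega$ if, for all $a,b$ satisfying \eqref{ell} and \eqref{lin}, every weak solution in any open subset of $\Omega$ agrees almost everywhere with a $C^\infty$ function.

The main example of \eqref{eq} is the Euler--Lagrange equation of
\begin{equation}\label{functional}
\int F(\nabla_Au)\,dx,\qquad F\in C^\infty(\R^m),\quad \lambda I\le D^2F\le\Lambda I .
\end{equation}
For $A=I$, smoothness of minimizers is the heart of Hilbert's nineteenth problem. De Giorgi \cite{DeG} and Nash \cite{Nash} settled it by proving continuity of solutions to linear equations with measurable coefficients, which applies to the derivatives of $u$. In the infinitely degenerate model $X=\diag(1,\dots,1,f(x_1))$, the corresponding continuity theorems \cite{KRSS21,KRSSII} require $f$ to vanish barely faster than every power. The linear equation $\dv_A\nabla_Au=0$ has smooth solutions in a far larger range. We show that nonlinear regularity holds in all of that range.

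\begin{theorem}[geometric smoothness]\label{th-geom}
Let $X=\diag(1,\dots,1,f)$ with $f$ smooth.
\begin{enumerate}
\item Let $n=2$ and $f=f(x_1,x_2)$. Then $X$ is nonlinearly hypoelliptic in $\Omega$ if and only if $\Omega$ contains no horizontal segment on which $f$ vanishes identically.
\item Let $n\ge3$ and $0\in\Omega$, and let $f=f(x_1)\ge0$ be even, nondecreasing in $|x_1|$, and zero exactly at $x_1=0$. Then $X$ is nonlinearly hypoelliptic in $\Omega$ if and only if
\begin{equation}\label{KS}
\lim_{r\to0^+}r\ln f(r)=0 .
\end{equation}
\end{enumerate}
\end{theorem}

For $f=e^{-|x_1|^{-\sigma}}$ the theorem allows every $\sigma>0$ in the plane, and exactly $\sigma<1$ in higher dimensions.

For general vector fields, write $\delta_kv(x)=v(x+k)-v(x)$ and $\|v\|_A=\|v\|_{L^2}+\|\nabla_Av\|_{L^2}$. We say that $X$ satisfies the \emph{superlogarithmic estimate} in $\Omega$ if for each $\Omega'\Subset\Omega$ there is a function $\varepsilon(t)$, tending to $0$ with $t$, such that
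\begin{equation}\label{SL}
\ln\frac1t\;\|\delta_kv\|_{L^2}\le\varepsilon(t)\|v\|_A,\qquad |k|\le t<1,\quad v\in C_c^\infty(\Omega').
\end{equation}
This follows from Morimoto's condition \cite{Mor} that for every $\epsilon>0$
\begin{equation}\label{Mor}
\|\ln(e+|\xi|)\,\widehat v\|_{L^2}\le\epsilon\|\nabla_Av\|_{L^2}+C_{\epsilon,\Omega'}\|v\|_{L^2},\qquad v\in C_c^\infty(\Omega');
\end{equation}
see Remark \ref{rem-Mor}. It therefore holds under H\"ormander's bracket condition \cite{Hor}, and also for many systems of infinite type \cite{Chr,Mor}.

\begin{theorem}[geometric characterization]\label{th-char}
If $X$ satisfies the superlogarithmic estimate in $\Omega$, then $X$ is nonlinearly hypoelliptic in $\Omega$. In particular, all local minimizers of \eqref{functional} are $C^\infty$.

Moreover, let $\Omega=I\times\Omega_0$ with $I$ an open interval, and let $X$ consist of $\partial_1$ and an arbitrary system $X'$ of smooth vector fields on $\Omega_0$. Then the following are equivalent:
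\begin{enumerate}
\item[(a)] $X$ is nonlinearly hypoelliptic in $\Omega$;
\item[(b)] weak solutions of the linear equation $\dv_A\nabla_Au=0$ in open subsets of $\Omega$ are smooth;
\item[(c)] $X'$ satisfies the superlogarithmic estimate in $\Omega_0$.
\end{enumerate}
\end{theorem}

Both theorems are deduced in Section \ref{sec-geom} from an abstract result, Theorem \ref{th-abs} below.

\subsection{Relation to other results in the literature}

For linear operators with smooth coefficients, Fedi\u{\i} \cite{Fed} proved that $\partial_1^2+f(x_1)^2\partial_2^2$ is hypoelliptic whenever $f$ vanishes only at $0$. Kusuoka and Stroock \cite{KuSt} found condition \eqref{KS} in three dimensions. Morimoto \cite{Mor} proved that \eqref{Mor} is sufficient for hypoellipticity, and necessary for a class of operators with a separated variable. The equivalence of (b) and (c) above is essentially his; the new assertion is (a). Christ \cite{Chr} gave a more general sufficient condition, which also covers Fedi\u{\i}'s operator.

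Our starting point is the work of Korobenko, Rios, Sawyer and Shen on operators $\dv\mathcal A(x,u)\nabla u$ with rough $\mathcal A$ comparable to $A$. Put $f_{k,\sigma}(r)=r^{(\ln^{(k)}1/r)^\sigma}$. In \cite{KRSS23} they carry out a Moser iteration based on Orlicz--Sobolev inequalities, and obtain local boundedness in the plane for $f_{1,\sigma}$, $\sigma<1$. Their memoir \cite{KRSS21} gives local boundedness for $e^{-r^{-\sigma}}$, $\sigma<1$, and continuity for $f_{3,\sigma}$, $\sigma<1$. Continuity for inhomogeneous planar equations is obtained in \cite{KRSSII} for $f_{3,\sigma}$, $\sigma<\frac12$. The trace method \cite{KoSa} reaches stronger degeneracies for planar linear equations whose coefficients depend on $x_1$ alone. These papers allow measurable coefficients, which we do not.

The closest nonlinear smoothness theorems are of three kinds. Rios, Sawyer and Wheeden \cite{RSW} show that \emph{continuous} weak solutions are smooth for a class of infinitely degenerate equations with principal part $\dv\mathcal A(x,u)\nabla u$. Their matrices need not be built from smooth vector fields, so their theorem is not contained in ours. Morimoto and Xu \cite{MoXu03,MoXu07} treat \emph{semilinear} equations under logarithmic estimates. For principal parts that are nonlinear in the gradient, Capogna \cite{Cap97,Cap99} and Citti and Mukherjee \cite{CiMu} work with vector fields of \emph{finite type}, namely Carnot groups and systems of step two. We know of no earlier smoothness theorem for finite energy solutions that allows both infinite degeneracy and a principal part nonlinear in the gradient.

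\subsection{The abstract setting}

Our only assumption on the vector fields is the existence of suitable cutoff functions. It is modelled on Christ's hypothesis in \cite{Chr}, but is local rather than microlocal, and is written with differences.

\begin{definition}[Logarithmic cutoffs]\label{def-cut}
Let $\cU\Subset\Omega$ be an open neighbourhood of $x_0$. Let $\psi\in C_c^\infty(\cU)$ satisfy $0\le\psi\le1$ and $\psi=1$ near $x_0$, and set
\[
\Gamma_t(x)=1+|\nabla_A\psi(x)|\ln\frac1t .
\]
We call $\psi$ a \emph{logarithmic cutoff} at $(x_0,\cU)$ if there is a function $\varepsilon(t)$, tending to $0$ with $t$, such that for all small $t$
\begin{equation}\label{LC}
\|\Gamma_t\,\delta_kv\|_{L^2}\le\varepsilon(t)\|v\|_A,\qquad |k|\le t,\quad v\in C_c^\infty(\cU).
\end{equation}
We say that $X$ \emph{admits logarithmic cutoffs} in $\Omega$ if every $x_0\in\Omega$ has arbitrarily small neighbourhoods $\cU$ for which such a $\psi$ exists.
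\end{definition}

Under \eqref{SL} every cutoff is logarithmic. We will also treat the natural growth conditions
\begin{equation}\label{nat}
|a|+|\partial_xa|+|\partial_za|+|\partial_\xi b|\le\Lambda(1+|\xi|),\qquad
|b|+|\partial_xb|+|\partial_zb|\le\Lambda(1+|\xi|)^2 .
\end{equation}

\begin{theorem}[abstract smoothness]\label{th-abs}
Suppose that $X$ admits logarithmic cutoffs in $\Omega$, and let $u$ be a weak solution of \eqref{eq}. Then $u\in C^\infty(\Omega)$ in each of the following cases:
\begin{enumerate}
\item[(i)] conditions \eqref{ell} and \eqref{lin} hold;
\item[(ii)] $u$ is continuous, and \eqref{ell} and \eqref{nat} hold for $z$ in each bounded set, with constants depending on the set;
\item[(iii)] $u$ and $\nabla_Au$ are locally bounded, and $\eta\cdot(\partial_\xi a)\eta>0$ everywhere for all $\eta\ne0$.
\end{enumerate}
\end{theorem}

\begin{remark}
Case (ii) includes $-\dv\mathcal A(x,u)\nabla u=\phi_0-\dv_A\vec\phi_1$, the equation of \cite{KRSS23}, when the data are smooth and $\mathcal A=X^{\mathrm{tr}}G(x,u)X$ with $G$ smooth and positive definite. We do not know whether continuity can be dropped from (ii) in this generality. Case (iii) includes the minimal surface equation $\dv_A\big(\nabla_Au/\sqrt{1+|\nabla_Au|^2}\big)=0$.
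\end{remark}

The proof never uses regularity for a degenerate linear equation with measurable coefficients. It has three steps.

First we show that $u$ is H\"older continuous with \emph{every} exponent $s<1$ in the Euclidean metric (Sections \ref{sec-cacc} and \ref{sec-moser}). We double the variables, as in Kru\v{z}kov's method, and test the equation for $u(x)-u(y)$ with Moser's power functions. The weights of variable order come from the linear theory \cite{Chr,Mor}.

Next we show that $\nabla_Au$ is H\"older continuous (Section \ref{sec-grad}). Since $u$ is almost Lipschitz, adding a viscosity of size $r$ at scale $r$ creates only a small error. The regularized equation is uniformly elliptic after an affine change of variables, so the classical De Giorgi--Nash theorem applies to it.

Finally we bootstrap to $C^\infty$ with the paralinearization of Bony and Meyer (Section \ref{sec-smooth}).

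\section{Caccioppoli inequalities for differences of weak solutions}\label{sec-cacc}

In Sections \ref{sec-cacc}--\ref{sec-smooth} we assume that $X$ admits logarithmic cutoffs and that $u$ is a weak solution in case (i) or (ii). Case (iii) is reduced to case (i) at the end. We write
\[
w=\nabla_Au,\qquad N=1+|u|+|w|,\qquad \ba=a(x,u,w),\qquad \bb=b(x,u,w).
\]
Fix a Euclidean ball $B_0\Subset\Omega$. Constants denoted $C_0$ depend only on $\lambda,\Lambda$, the vector fields on $B_0$, the exponent $p$ when present, and in case (ii) on $\sup_{B_0}|u|$. Constants denoted $C$ or implied by $\lesssim$ may also depend on $u$, on other exponents and on cutoff functions, but never on the scale. By the structure conditions,
\begin{equation}\label{coer}
|\ba|\le C_0N,\qquad \ba\cdot w\ge C_0^{-1}N^2-C_0(1+u^2)\qquad\text{in }B_0 .
\end{equation}

By Friedrichs' lemma, a compactly supported $v$ with $\|v\|_A<\infty$ is the limit of its mollifications in this norm. Hence the usual product and chain rules hold, and \eqref{LC} extends to such $v$ supported in $\cU$. Such $v$ can also be used as test functions in \eqref{eq}, provided in case (ii) that they are bounded.

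\subsection{The two-point equation}

On $B_0\times B_0$ we use the gradient $\DD=\nabla_A^x+\nabla_A^y$. Its essential property is that
\begin{equation}\label{diag}
\Big|\DD\Big[\chi\Big(\frac{y-x}t\Big)\Big]\Big|=\frac1t\Big|\big(X(y)-X(x)\big)(\nabla\chi)\Big(\frac{y-x}t\Big)\Big|\le C_\chi
\qquad\text{for }\chi\in C_c^\infty(\R^n).
\end{equation}
Call $\varphi(x,y)$ \emph{admissible} if it has compact support in $B_0\times B_0$, if $\varphi$, $\nabla_A^x\varphi$ and $\nabla_A^y\varphi$ are in $L^2$, and if in case (ii) it is bounded. With $d=(\dv X_1,\dots,\dv X_m)$ we have
\begin{equation}\label{parts}
\int\nabla_A^y\varphi\,dy=-\int d(y)\varphi\,dy .
\end{equation}
Testing \eqref{eq} with $\varphi(\cdot,y)$ and integrating in $y$ therefore gives
\begin{equation}\label{one}
\iint\ba(x)\cdot\DD\varphi=\iint\big(\bb(x)-d(y)\cdot\ba(x)\big)\varphi .
\end{equation}
Set $K=1$ in case (i) and $K=N(x)+N(y)$ in case (ii), and put
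\[
U=u(x)-u(y),\qquad N_*=\min\{N(x),N(y)\},\qquad \Theta=K|U|+|x-y|N_* .
\]
Note that $\DD U=w(x)-w(y)$.

\begin{lemma}\label{lem-two}
There are a measurable matrix $M$, vector $F$ and scalar $G$ on $B_0\times B_0$ with
\[
\eta\cdot M\eta\ge\lambda|\eta|^2,\qquad |M|\le\Lambda,\qquad |F|\le C_0\Theta,\qquad |G|\le C_0K(|\DD U|+\Theta),
\]
such that for every admissible $\varphi$
\begin{equation}\label{two}
\iint(M\,\DD U+F)\cdot\DD\varphi=\iint G\varphi .
\end{equation}
\end{lemma}

\begin{proof}
Subtract from \eqref{one} the same identity with the roles of $x$ and $y$ exchanged. This gives $\iint(\ba(x)-\ba(y))\cdot\DD\varphi=\iint G\varphi$, where
\[
G=\bb(x)-\bb(y)-d(y)\cdot\ba(x)+d(x)\cdot\ba(y).
\]
By symmetry it suffices to consider points where $N(y)\le N(x)$. Pass from $(x,u(x),w(x))$ to $(y,u(y),w(y))$ by changing the last argument, then the second, then the first. For $a$, the first change equals $M\,\DD U$, where $M$ is an average of $\partial_\xi a$. The other two changes are at most $C_0K|U|$ and $C_0|x-y|N(y)$, and their sum is $F$. For $b$, the three changes are at most $C_0K|\DD U|$, $C_0K^2|U|$ and $C_0K|x-y|N(y)$. Finally,
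\[
|d(y)\cdot\ba(x)-d(x)\cdot\ba(y)|\le C_0|\ba(x)-\ba(y)|+C_0|x-y|N(y).\qedhere
\]
\end{proof}

The next lemma controls the factors of $N$ that occur in $\Theta$.

\begin{lemma}\label{lem-N}
\begin{enumerate}
\item In case (i), if $u\in L^p_\loc(\Omega)$ with $p\ge2$, then $(1+|u|)^{p-2}N^2\in L^1_\loc(\Omega)$.
\item Let $\varphi=|U|^{q-1}U\rho$ with $q\ge1$ and $\rho\in C_c^\infty(B_0\times B_0)$. In case (i), let $c=0$ and assume $u\in L^p_\loc(\Omega)$ for all $p<\infty$. In case (ii), let $c$ be a constant with $|u(x)-c|\le1/C_0$ on $\supp\rho$, for a sufficiently large $C_0$. Then
\begin{equation}\label{absorb}
\iint N(x)^2\varphi^2\le C_0\iint\Big((u(x)-c)^2|\DD\varphi|^2+(1+u(x)^2)\varphi^2\Big).
\end{equation}
The same statement holds with $y$ in place of $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), let $u_L=\min\{|u|,L\}$ and test \eqref{eq} with $\eta^2u_L^{p-2}u$, where $\eta\in C_c^\infty(B_0)$. By \eqref{coer}, the bound $|\bb|\le C_0N$ and Young's inequality,
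\[
\int\eta^2u_L^{p-2}N^2\le C_0\int(\eta^2+|\nabla_A\eta|^2)\,u_L^{p-2}(1+u^2).
\]
Now let $L\to\infty$.

For (2), use $(u(x)-c)\varphi^2$ in \eqref{one}. In case (i), part (1) shows that this function is admissible and that all integrals are finite. By \eqref{coer},
\[
\iint N(x)^2\varphi^2\le C_0\iint\Big((1+u(x)^2)\varphi^2+|u(x)-c|\big(N(x)|\varphi||\DD\varphi|+N(x)^\nu\varphi^2\big)\Big),
\]
where $\nu=1$ in case (i) and $\nu=2$ in case (ii). Young's inequality, together with the smallness of $|u-c|$ when $\nu=2$, gives \eqref{absorb}.
\end{proof}

\subsection{Weights of variable order}

Fix $p\ge2$, $0<s<1$ and $x_0\in B_0$. Let $\psi$ be a logarithmic cutoff at $(x_0,\cU)$, where $\cU\Subset B_0$. Choose $\zeta\in C_c^\infty(\cU)$ equal to $1$ near $\supp\psi$, and $\chi\in C_c^\infty(\{|h|<2\})$ equal to $1$ for $|h|\le1$, both with values in $[0,1]$. For small $t>0$ define
\[
\varpi=\varpi_t(x)=t^{-s\psi(x)},\qquad V=\varpi(x)U,\qquad \omega=\zeta(x)\chi\Big(\frac{y-x}t\Big).
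\]
Let $d\mu$ be the restriction of $t^{-n}dx\,dy$ to $\{x\in\supp\zeta,\ |y-x|\le2t\}$, a subset of $\cU\times\cU$ for small $t$. Set
\[
\cE(t)=\int|V|^{p-2}|\DD V|^2\omega^2\,d\mu,\qquad \cM(t)=\int\Gamma_t(x)^2|V|^p\,d\mu .
\]

\begin{proposition}\label{prop-cacc}
Assume one of the following:
\begin{enumerate}
\item[(A)] case (i) holds, $u\in L^p_\loc(\Omega)$ and $s=1/p$;
\item[(B)] case (i) holds and $u\in L^q_\loc(\Omega)$ for all $q<\infty$;
\item[(C)] case (ii) holds and $\cU$ is sufficiently small, depending on $p$ and $u$.
\end{enumerate}
Then $\cE(t)\le C(1+\cM(t))$ for all small $t$.
\end{proposition}

\begin{proof}
We have $|\DD\varpi|\le\Gamma_t\varpi$, and $|\DD\omega|\le C$ by \eqref{diag}. Take $\varphi=\varpi|V|^{p-2}V\omega^2$ in \eqref{two}. Since $K|V|\le\varpi\Theta$,
\begin{align*}
\big|\varpi^{-1}\DD\varphi-(p-1)|V|^{p-2}\omega^2\,\DD V\big|&\le C\,\Gamma_t|V|^{p-1}\omega,\\
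\big|\varpi(M\,\DD U+F)-M\,\DD V\big|&\le C_0(\Gamma_t|V|+\varpi\Theta),\\
|G\varphi|&\le C_0\,\varpi\Theta\,|V|^{p-2}\big(|\DD V|+\Gamma_t|V|+\varpi\Theta\big)\omega^2 .
\end{align*}
Ellipticity and Young's inequality give $\cE\le C\cM+C_0\int|V|^{p-2}\varpi^2\Theta^2\omega^2d\mu$. When $u$ is unbounded, this is justified by first replacing $|V|^{p-2}$ with $\min\{|V|,L\}^{p-2}$, which only changes the factor $p-1$ to $1$ on $\{|V|>L\}$, and then letting $L\to\infty$. As $\varpi\Theta\le K|V|+2t^{1-s}N_*$, we obtain
\begin{equation}\label{cacc}
\cE\le C\cM+C_0\int K^2|V|^p\omega^2d\mu+C_0J,\qquad J=t^{2-2s}\int|V|^{p-2}N_*^2\,\omega^2d\mu .
\end{equation}
In case (i) the middle term is at most $C_0\cM$.

Under (A), Lemma \ref{lem-N}(1) gives
\[
J\lesssim t^{2-sp}\int\big(|u(x)|^{p-2}N(x)^2+|u(y)|^{p-2}N(y)^2\big)d\mu\lesssim t,
\]
which proves the claim.

Under (B) or (C) we know that $\cE<\infty$. Put $\phi=|V|^{p/2-1}V\omega$. Then
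\begin{equation}\label{phi}
\int(|\DD\phi|^2+\phi^2)\,d\mu\le C_0\cE+C\cM,\qquad J\le C+t^{2-2s}\int N(x)^2\phi^2d\mu .
\end{equation}

Under (B), inequality \eqref{absorb} bounds the last term of \eqref{phi} by
\[
C_0t^{2-2s}\int(1+u(x)^2)(|\DD\phi|^2+\phi^2)\,d\mu .
\]
The set where $1+u(x)^2\le t^{s-1}$ contributes at most $Ct^{1-s}(\cE+\cM)$. On its complement, $t^{-1}$ is bounded by a power of $1+|u(x)|$. There the integrand, including the factor $t^{-n}$ in $d\mu$, is at most
\[
C(1+|u(x)|)^qN(x)^2\,(1+|u(y)|)^qN(y)^2
\]
for some $q=q(n,p,s)$. This function is independent of $t$, and it is integrable on $B_0\times B_0$ by Lemma \ref{lem-N}(1). Thus $J\le C+Ct^{1-s}(\cE+\cM)$, and for small $t$ we absorb $\cE$ in \eqref{cacc}.

Under (C), let $\eta=\sup_\cU|u-u(x_0)|$. Applying \eqref{absorb} in $x$ and in $y$ with $c=u(x_0)$ gives
\[
\int K^2\phi^2d\mu\le C_0\eta^2\cE+C\cM .
\]
By \eqref{cacc} and \eqref{phi}, $\cE\le C(1+\cM)+C_0\eta^2\cE$. The constant $C_0$ does not depend on $\cU$, $\psi$ or $\zeta$, so $C_0\eta^2\le\frac12$ when $\cU$ is small enough.
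\end{proof}

\section{The Moser method for differences - H\"older continuity of solutions}\label{sec-moser}

Fix an even function $\kappa\ge0$ in $C_c^\infty(\{|h|<1\})$ with integral $1$. Write $\kappa_t=t^{-n}\kappa(\cdot/t)$ and $u_t=\kappa_t*u$.

The energy $\cE$ does not control $V$ as a function of $x$ alone, so \eqref{LC} cannot be applied to $V$ directly. It does control averages in $y$ of truncations of $V$. We apply \eqref{LC} to these averages and then integrate over the truncation level, as in Maz'ya's method.

\begin{proposition}\label{prop-diff}
Under any of the hypotheses (A), (B), (C), the quantity
\[
\mathcal N(t)=\sup_{|k|\le2t}\int_{\supp\zeta}\Gamma_t^2\,\varpi_t^p\,|\delta_ku|^p\,dx
\]
stays bounded as $t\to0$, and so do $\cM(t)$ and $\cE(t)$.
\end{proposition}

\begin{proof}
Clearly $\cM\lesssim\mathcal N$, so $\cE+\cM\lesssim1+\mathcal N$ by Proposition \ref{prop-cacc}. For $\ell\ge0$ let $S_\ell(z)=(|z|-\ell)_+\operatorname{sgn}z$, and define
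\[
v_\ell(x)=\int\Phi_\ell(x,y)\,dy,\qquad \Phi_\ell=\zeta(x)\kappa_t(y-x)S_\ell(V).
\]
Then $v_0=\zeta\varpi(u-u_t)$ and $|v_\ell-v_0|\le\ell$. By \eqref{parts}, $\nabla_Av_\ell=\int(\DD\Phi_\ell+d(y)\Phi_\ell)\,dy$. From \eqref{diag} and the Cauchy--Schwarz inequality we get
\begin{equation}\label{vl}
\|v_\ell\|_A^2\lesssim\int_{\{|V|\ge\ell\}}\big(|\DD V|^2\omega^2+V^2\big)\,d\mu .
\end{equation}

Let $0<\theta\le\frac12$, $|k|\le2\theta t$ and $x\in\supp\psi$. Until $\theta$ is fixed, all constants are independent of it. For small $t$ we have $\zeta(x)=\zeta(x+k)=1$, so
\[
\varpi(x+k)\,\delta_ku(x)=\delta_kv_0(x)+\varpi(x+k)\,\delta_ku_t(x)-\delta_k\varpi(x)\,(u-u_t)(x).
\]
Put $O(x)=t^{-n}\int_{|y-x|\le2t}|V|\,dy$, so that $\varpi|u-u_t|\lesssim O$. The formula
\[
\delta_ku_t(x)=\int\big(\kappa_t(y-x-k)-\kappa_t(y-x)\big)\big(u(y)-u(x)\big)\,dy
\]
gives $\varpi|\delta_ku_t|\lesssim\theta O$. Also $|\delta_k\varpi|\lesssim\theta\,t\ln(1/t)\,\varpi$, and in particular $\varpi(x+k)\approx\varpi(x)$. Hence, for every $\ell\ge0$,
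\[
D(x):=\big(\varpi(x+k)|\delta_ku(x)|-C\theta O(x)\big)_+\le|\delta_kv_\ell(x)|+2\ell .
\]
By \eqref{LC} and \eqref{vl},
\[
\int_{\supp\psi}\Gamma_t^2\,(D-2\ell)_+^2\,dx\lesssim\varepsilon(t)^2\int_{\{|V|\ge\ell\}}\big(|\DD V|^2\omega^2+V^2\big)\,d\mu .
\]
If $p=2$, take $\ell=0$. If $p>2$, multiply by $\ell^{p-3}$ and integrate over $\ell>0$. In both cases
\[
\int_{\supp\psi}\Gamma_t^2D^p\,dx\lesssim\varepsilon(t)^2(\cE+\cM).
\]
Jensen's inequality gives $\int_{\supp\psi}\Gamma_t^2O^p\,dx\lesssim\cM$. Consequently
\[
\sup_{|k|\le2\theta t}\int_{\supp\psi}\Gamma_t^2\varpi_t^p|\delta_ku|^p\,dx\lesssim\big(\theta^p+\varepsilon(t)^2\big)\big(1+\mathcal N(t)\big).
\]

We have $\varpi_{\theta t}\le\theta^{-s}\varpi_t$, and $\Gamma_{\theta t}\le2\Gamma_t$ when $t\le\theta$. Outside $\supp\psi$ both weights equal $1$, and $u\in L^p(\cU)$. Therefore
\[
\mathcal N(\theta t)\le C\big(\theta^{(1-s)p}+\theta^{-sp}\varepsilon(t)^2\big)\big(1+\mathcal N(t)\big)+C .
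\]
Choose $\theta$, and then $t_0$, so that $\mathcal N(\theta t)\le\frac12\mathcal N(t)+C$ for $t\le t_0$. Since $\mathcal N$ is bounded on $[\theta t_0,t_0]$, it is bounded on $(0,t_0]$.
\end{proof}

\begin{theorem}\label{th-holder}
For every $s\in(0,1)$ we have $u\in C^s_\loc(\Omega)$. Moreover, for $\Omega'\Subset\Omega$ and small $t$,
\begin{equation}\label{moll}
\|\nabla u_t\|_{L^\infty(\Omega')}\lesssim t^{s-1},\qquad \|\nabla_Au_t-w\|_{L^2(\Omega')}\lesssim t^s .
\end{equation}
\end{theorem}

\begin{proof}
Whenever Proposition \ref{prop-diff} applies, it gives $\|\delta_ku\|_{L^p(\{\psi=1\})}\lesssim|k|^s$ for small $k$. Since $B_0$ and $x_0$ are arbitrary, $u$ then belongs to the Euclidean fractional Sobolev space $W^{s',p}_\loc(\Omega)$ for every $s'<s$.

In case (i), hypothesis (A) and the Sobolev embedding with $s'=1/(2p)$ show that $u\in L^p_\loc$ implies $u\in L^{2np/(2n-1)}_\loc$. Iterating from $p=2$, we find that (B) holds. In case (ii) we use (C). So in both cases Proposition \ref{prop-diff} applies for all $p\ge2$ and $s<1$. Morrey's embedding gives $u\in C^s_\loc$ for all $s<1$, and the first bound in \eqref{moll} follows.

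For the second, take $p=2$. Near $x_0$ we have $v_0=t^{-s}(u-u_t)$, and $\|v_0\|_A^2\lesssim\cE+\cM\lesssim1$ by \eqref{vl}.
\end{proof}

\section{The De Giorgi--Nash theorem on ellipsoids - continuity of the $A$-gradient}\label{sec-grad}

In this section the hypothesis on $X$ enters only through Theorem \ref{th-holder}. We use Campanato's comparison method together with a Riemannian regularization, whose size we tie to the scale.

Let $\BB$ be the unit ball of $\R^n$. We need the De Giorgi--Nash theorem in the following form. Suppose that $\Psi:\R^n\to\R^n$ is $C^1$ with bounded, uniformly positive definite derivative, and that $Z\in H^1(\BB)$ solves $\dv\Psi(\nabla Z)=0$. Then
\begin{equation}\label{DGN}
\osc_{\theta\BB}\nabla Z\le C\theta^\alpha\inf_{c\in\R^n}\|\nabla Z-c\|_{L^2(\BB)},\qquad 0<\theta\le\tfrac12,
\end{equation}
where $C$ and $\alpha>0$ depend only on $n$ and the ellipticity bounds. This is \cite[Theorems 8.17 and 8.22]{GiTr} applied to the functions $\partial_iZ-c_i$, which lie in $H^1_\loc$ and solve a uniformly elliptic linear equation.

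Fix a ball $B_1\Subset B_0$. For $x\in B_1$ and small $r>0$ define
\[
T(x,r)=(A(x)+rI)^{1/2},\qquad E(x,r)=x+rT(x,r)\BB .
\]
The ellipsoid $E(x,r)$ lies between the Euclidean balls about $x$ of radii $r^{3/2}$ and $Cr$. Diagonalizing $A(x)$ shows that for $0<\theta\le1$
\begin{equation}\label{nest}
x+\theta^{3/2}rT(x,r)\BB\subset E(x,\theta r)\subset x+\theta rT(x,r)\BB .
\end{equation}
Write $\langle h\rangle_E$ for the mean of $h$ over $E$, and $\|h\|_E=\langle|h|^2\rangle_E^{1/2}$. With $E=E(x,r)$, let
\[
e(r)=\|w-\langle w\rangle_E\|_E,\qquad H(r)=1+|\langle w\rangle_E|+e(r).
\]

\begin{lemma}\label{lem-excess}
For $0<\theta\le\frac12$ and small $r$, uniformly in $x\in B_1$,
\[
e(\theta r)\le C\theta^\alpha e(r)+C_\theta\,r^{1/4}H(r).
\]
\end{lemma}

\begin{proof}
Write $E=E(x,r)$, $T=T(x,r)$ and $H=H(r)$. Freeze the coefficients at $x$ and add a viscosity, by setting
\[
\cD h=\big(X(x)\nabla h,\ \sqrt r\,\nabla h\big)\in\R^{m+n},\qquad \bar a(\xi,\eta)=\big(a(x,u(x),\xi),\ \eta\big).
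\]
Let $\tilde u=u_t$ with $t=r^{2n}$. By \eqref{moll} with $s=1-\frac1{8n}$, and since $|E|\gtrsim r^{3n/2}$,
\[
\sup_E|\nabla\tilde u|\lesssim r^{-1/4},\qquad \|\nabla_A\tilde u-w\|_E\lesssim t^{1/2}r^{-3n/4}\le r^{1/4}.
\]
On $E$ we have $|X-X(x)|\lesssim r$. Since $u$ is bounded and $\frac12$-H\"older on $B_0$, in both cases (i) and (ii) we also have, on $E$,
\[
|\ba|\lesssim1+|w|,\qquad |\bb|\lesssim(1+|w|)^2,\qquad |a(x,u(x),w)-\ba|\lesssim r^{1/2}(1+|w|).
\]
It follows that
\begin{equation}\label{approx}
\|\cD\tilde u-(w,0)\|_E\lesssim r^{1/4},\qquad \|\bar a(\cD\tilde u)-(\ba,0)\|_E\lesssim r^{1/4}H .
\end{equation}

The map $\bar a$ is Lipschitz and strongly monotone, uniformly in $x$ and $r$. So there is $g\in\tilde u+H^1_0(E)$ with
\[
\int_E\bar a(\cD g)\cdot\cD\varphi=0\qquad\text{for all }\varphi\in H^1_0(E).
\]
Take $\varphi=\tilde u-g$. By the maximum principle, $|\varphi|\le\osc_E\tilde u\lesssim r^{3/4}$. Extended by zero, $\varphi$ is a test function for \eqref{eq}, and $|(X(x)-X)\nabla\varphi|\lesssim r^{1/2}|\cD\varphi|$. Monotonicity and \eqref{approx} now give
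\begin{align*}
c\|\cD\varphi\|_E^2\le\langle\bar a(\cD\tilde u)\cdot\cD\varphi\rangle_E
&\le\langle\ba\cdot\nabla_A\varphi\rangle_E+Cr^{1/4}H\|\cD\varphi\|_E\\
&=\langle\bb\varphi\rangle_E+Cr^{1/4}H\|\cD\varphi\|_E
\le Cr^{3/4}H^2+Cr^{1/4}H\|\cD\varphi\|_E .
\end{align*}
Thus $\|\cD\varphi\|_E\lesssim r^{1/4}H$, and
\begin{equation}\label{close}
\|\cD g-(w,0)\|_E\lesssim r^{1/4}H .
\end{equation}

Now put $Z(y)=r^{-1}g(x+rTy)$ for $y\in\BB$. Then $\nabla Z=T\nabla g$ and $\cD g=Q\nabla Z$, where $Q\eta=(X(x)T^{-1}\eta,\sqrt r\,T^{-1}\eta)$. By the definition of $T$, the map $Q:\R^n\to\R^{m+n}$ is an isometry. Hence $Z$ solves
\[
\dv\big(Q^{\mathrm{tr}}\bar a(Q\nabla Z)\big)=0\quad\text{in }\BB,
\]
and the ellipticity bounds of this equation depend only on $\lambda$ and $\Lambda$. By \eqref{DGN}, \eqref{nest} and \eqref{close},
\[
\osc_{E(x,\theta r)}\cD g\lesssim\theta^\alpha\|\cD g-\langle\cD g\rangle_E\|_E\lesssim\theta^\alpha\big(e(r)+r^{1/4}H\big).
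\]
Since $|E(x,\theta r)|\ge\theta^{3n/2}|E|$, one more use of \eqref{close} completes the proof.
\end{proof}

\begin{theorem}\label{th-grad}
There is $\beta>0$ such that $w=\nabla_Au\in C^\beta_\loc(B_0)$ in the Euclidean metric.
\end{theorem}

\begin{proof}
Fix $\theta$ with $C\theta^\alpha\le\frac14$ in Lemma \ref{lem-excess}; this choice depends only on $n,\lambda,\Lambda$. Let $r_j=\theta^jr_0$, $e_j=e(r_j)$, $w^{(j)}=\langle w\rangle_{E(x,r_j)}$ and $M_j=1+|w^{(j)}|$. If $r_0$ is small, then
\[
e_{j+1}\le\tfrac12e_j+Cr_j^{1/4}M_j,\qquad |w^{(j+1)}-w^{(j)}|\le C_1e_j ,
\]
with $C_1=\theta^{-3n/4}$. Hence
\[
M_{j+1}+2C_1e_{j+1}\le\big(1+Cr_j^{1/4}\big)(M_j+2C_1e_j).
\]
The initial values are bounded uniformly in $x\in B_1$, so all the $M_j$ are too. It follows that $e_j\lesssim r_j^\gamma$ for some $\gamma=\gamma(\theta)>0$, and that $w^{(j)}$ converges to a limit $w^*(x)$ with
\begin{equation}\label{camp}
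\|w-w^*(x)\|_{E(x,r_j)}\lesssim r_j^\gamma .
\end{equation}

The support function of $T(x,r)\BB$ is $\eta\mapsto|(X(x)\eta,\sqrt r\,\eta)|$. It is at least $\sqrt r\,|\eta|$, and it changes by $O(r|\eta|)$ when $x$ moves by $O(r)$. So for small $r$ and $|x-x'|\le Cr$,
\begin{equation}\label{shape}
\tfrac12T(x,r)\BB\subset T(x',r)\BB\subset2T(x,r)\BB .
\end{equation}
If $|x-x'|\le\frac12r_j^{3/2}$, then $x'+\frac12r_jT(x,r_j)\BB$ lies in both $E(x,r_j)$ and $E(x',r_j)$, and has measure comparable to each. By \eqref{camp}, $|w^*(x)-w^*(x')|\lesssim r_j^\gamma$. Thus $w^*\in C^{2\gamma/3}(B_1)$.

It remains to identify $w^*$ with $w$. Let $B_2\Subset B_1$ and $y\in B_2$. By \eqref{shape}, every $x\in y+\frac12r_jT(y,r_j)\BB$ satisfies $y\in E(x,r_j)$ and $|E(x,r_j)|\approx|E(y,r_j)|$. For large $j$, Fubini's theorem therefore gives
\[
\int_{B_2}|w-w^*|\,dy\lesssim\int_{B_1}\big\langle\mathbf 1_{B_2}|w-w^*|\big\rangle_{E(x,r_j)}\,dx .
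\]
The right side tends to $0$, by \eqref{camp} and the uniform continuity of $w^*$. So $w=w^*$ almost everywhere.
\end{proof}

\section{Paralinearization - abstract smoothness}\label{sec-smooth}

Let $1=\sum_{j\ge0}\Delta_j$ be a standard Littlewood--Paley decomposition, with $\Delta_0$ supported in frequencies $|\xi|\le2$ and $\Delta_j$ in $2^{j-1}\le|\xi|\le2^{j+1}$ for $j\ge1$. In this section $\|\cdot\|$ is the norm of $L^2(\R^n)$. The following lemma is a form of Bony's theorem \cite{Bony}; we include the proof by Meyer's telescoping argument \cite{Mey}.

\begin{lemma}\label{lem-para}
Let $0<\beta<1$ and $s\ge0$. Let $W\in C^\beta\cap H^s(\R^n)$ be vector valued with compact support, and let $\Psi\in C_c^\infty$ satisfy $\Psi(0)=0$. Then
\[
\|\Delta_j\Psi(W)-\Psi'(W)\Delta_jW\|\lesssim2^{-j(s+\beta)} .
\]
\end{lemma}

\begin{proof}
We have $\Psi(W)=\sum_km_k\Delta_kW$, where $m_k=\int_0^1\Psi'\big(\sum_{i<k}\Delta_iW+\tau\Delta_kW\big)d\tau$. Since $W\in C^\beta\cap H^s$,
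\[
\|m_k-\Psi'(W)\|_{L^\infty}\lesssim2^{-k\beta},\qquad \|\nabla^lm_k\|_{L^\infty}\lesssim2^{k(l-\beta)}\quad(l\ge1),\qquad \|\Delta_kW\|\lesssim2^{-ks}.
\]
If $|k-j|\ge3$, only frequencies of $m_k$ of size at least $2^{\max\{j,k\}-2}$ contribute to $\Delta_j(m_k\Delta_kW)$. This term therefore has norm $\lesssim2^{-l\max\{j,k\}}2^{k(l-\beta-s)}$. With $l>s+\beta$, these bounds sum to $O(2^{-j(s+\beta)})$.

If $|k-j|\le2$, commute $\Delta_j$ with $m_k$ and then replace $m_k$ by $\Psi'(W)$. Each step costs $O(2^{-j(s+\beta)})$, and what remains sums to $\Psi'(W)\Delta_jW$.
\end{proof}

By Theorems \ref{th-holder} and \ref{th-grad} we can fix $\beta\in(0,\frac12]$ with $u,w\in C^\beta_\loc(B_0)$.

\begin{proposition}\label{prop-boot}
If $u,w\in H^s_\loc(B_0)$ for some $s\ge0$, then $u,w\in H^{s+\beta/2}_\loc(B_0)$.
\end{proposition}

\begin{proof}
Fix $x_0\in B_0$, and let $\cU$, $\psi$, $\zeta$ be as in Section \ref{sec-cacc}.

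\emph{Step 1: localization.} After a translation we may assume $0\notin B_0$. Choose $\zeta_1\in C_c^\infty(B_0)$ equal to $1$ near $\overline\cU$. Cut off $X$ away from $\supp\zeta_1$, so that $X\in C_c^\infty(\R^n)$. Replace $u$ by $\zeta_1u$ and $w$ by $\nabla_A(\zeta_1u)$, and put $W=(\zeta_1x,u,w)$. Multiply $a$ and $b$ by a function in $C_c^\infty(B_0\times\R\times\R^m)$ that equals $1$ near $W(\overline\cU)$.

Now $\ba=a(W)$ and $\bb=b(W)$ are in $L^2(\R^n)$, and the distribution $h=\dv_A\ba+\bb\in H^{-1}$ vanishes in $\cU$. For $f=u,w,\ba,\bb,h$ write $f_j=2^{js}\Delta_jf$. Both $\|\zeta h_j\|$ and $\|\Delta_j(\zeta_1x)\|$ decay faster than any power of $2^{-j}$. The norms $\|u_j\|$ and $\|w_j\|$ are bounded, and Lemma \ref{lem-para} gives the pointwise bounds
\begin{equation}\label{para}
|\ba_j-Mw_j|\le C|u_j|+R_j,\qquad |\bb_j|\le C(|u_j|+|w_j|)+R_j,\qquad \|R_j\|\lesssim2^{-j\beta}.
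\end{equation}
Here $M=\partial_\xi a(W)$ is bounded on $\R^n$ and uniformly positive definite on $\cU$.

\emph{Step 2: weights.} In this proof let $\varpi_j=2^{j\beta\psi}$, and write $\Gamma_j$ for $\Gamma_t$ with $t=2^{-j}$. Each of these two weights $\rho_j$ satisfies
\[
\rho_j(x)\lesssim\rho_j(y)\,(1+2^j|x-y|).
\]
For $\varpi_j$ this follows by treating $|x-y|\le2^{-j/2}$ and $|x-y|>2^{-j/2}$ separately. Call a family of operators \emph{local} if its kernels are $O\big(2^{jn}(1+2^j|x-y|)^{-n-3}\big)$. By Young's inequality, local operators are uniformly bounded for the norms $\|\varpi_j\,\cdot\,\|$ and $\|\Gamma_j\varpi_j\,\cdot\,\|$.

Let $Y$ be a first order operator with coefficients in $C_c^\infty$. An integration by parts shows that $[\Delta_j,Y]$ is local. For $|k-j|\ge3$, the operator $[\Delta_j,Y]\Delta_k=\Delta_jY\Delta_k$ has $L^2$ norm $O(2^{-l\max\{j,k\}})$ for every $l$. Hence, for $f\in L^2$,
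\begin{equation}\label{comm}
2^{js}\|\varpi_j[\Delta_j,Y]f\|\lesssim\|f\|+\max_{|k-j|\le2}\|\varpi_kf_k\| .
\end{equation}
The same bound holds without the weights, so $\|\nabla_Au_j\|\lesssim1$. Define
\[
P_j=\|\Gamma_j\varpi_ju_j\|,\qquad Q_j=P_j+\|\varpi_j\nabla_Au_j\|,
\]
and let $P_j^*=1+\max_{|k-j|\le4}P_k$ and $Q_j^*=1+\max_{|k-j|\le4}Q_k$. We know that $Q_j\lesssim2^j$, and we will show that $Q_j$ is bounded.

\emph{Step 3: the logarithmic cutoff.} The function $\sum_l|e^{i\xi_l}-1|^2$ has no zeros for $0<|\xi|\le3$. Dividing by it on the Fourier side, we can write, for $j\ge1$,
\[
u_j=\sum_{l=1}^nL_{l,j}\,\delta_{k_l}u_j,
\]
where $k_l$ is $2^{-j}$ times the $l$th unit vector and the $L_{l,j}$ are local convolution operators. We have $\Gamma_j\varpi_j=1$ wherever $\zeta\ne1$, and $\Gamma_j|\delta_{k_l}(\zeta\varpi_j)|\lesssim j^22^{j\beta-j}\lesssim1$. Also $\|\zeta\varpi_ju_j\|_A\lesssim Q_j$. So \eqref{LC} gives, for large $j$,
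\begin{equation}\label{PQ}
P_j\lesssim\sum_l\|\Gamma_j\varpi_j\delta_{k_l}u_j\|\lesssim1+\sum_l\|\Gamma_j\delta_{k_l}(\zeta\varpi_ju_j)\|\lesssim1+\varepsilon(2^{-j})Q_j .
\end{equation}

\emph{Step 4: the energy estimate.} By \eqref{comm},
\begin{equation}\label{wj}
\|\varpi_j(w_j-\nabla_Au_j)\|\lesssim1+\max_{|k-j|\le2}P_k .
\end{equation}
Since $\|\varpi_jR_j\|\lesssim1$, this and \eqref{para} give
\[
\|\varpi_j(\ba_j-M\nabla_Au_j)\|\lesssim P_j^*,\qquad \|\varpi_j\ba_j\|+\|\varpi_j\bb_j\|\lesssim1+\max_{|k-j|\le2}Q_k .
\]
Moreover,
\[
-\dv_A\ba_j=G_j:=\bb_j-h_j+2^{js}[\Delta_j,\dv_A]\ba ,
\]
and $\|\zeta\varpi_jG_j\|\lesssim Q_j^*$ by \eqref{comm}. Multiply this equation by $\zeta^2\varpi_j^2u_j$ and integrate by parts. Using $|\nabla_A(\zeta^2\varpi_j^2)|\lesssim\Gamma_j\varpi_j^2$, we get
\[
\|\zeta\varpi_j\nabla_Au_j\|^2\lesssim Q_jP_j+P_j^*Q_j+Q_j^*P_j .
\]
As $\varpi_j=1$ wherever $\zeta\ne1$, we conclude that $Q_j^2\lesssim P_j^*Q_j^*$.

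By \eqref{PQ}, $P_j^*\le C+o(1)Q_j^*$ as $j\to\infty$. Therefore, after enlarging $C$,
\[
Q_j\le2^{-5}\max_{|k-j|\le4}Q_k+C\qquad\text{for all }j\ge0 .
\]
The quantity $Z_j=\sup_k2^{-|k-j|}Q_k$ is finite and satisfies $Z_j\le\frac12Z_j+C$. Thus $Q_j\le Z_j\le2C$.

Together with \eqref{wj}, this shows that $\Delta_ju$ and $\Delta_jw$ are $O(2^{-j(s+\beta)})$ in $L^2(\{\psi=1\})$. Let $\eta\in C_c^\infty$ be supported in $\{\psi=1\}$. The operators $\Delta_k\eta\Delta_j$ with $|k-j|\ge3$ are negligible, as in Step 2. So $\|\Delta_k(\eta u)\|+\|\Delta_k(\eta w)\|\lesssim2^{-k(s+\beta)}$, and $\eta u,\eta w\in H^{s+\beta/2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th-abs}]
In cases (i) and (ii), iterate Proposition \ref{prop-boot} starting from $s=0$. This gives $u\in C^\infty(B_0)$, and $B_0\Subset\Omega$ was arbitrary.

In case (iii), let $\Omega'\Subset\Omega$ and choose $R>0$ with $|u|,|w|\le R$ on $\Omega'$. Let $\tau\in C_c^\infty(\R)$ satisfy $\tau(z)=z$ for $|z|\le R$, and let $\chi\in C_c^\infty(\R^m)$ equal $1$ for $|\xi|\le3R$. Let $G$ be a smooth convex function with bounded Hessian, which vanishes for $|\xi|\le R$ and is uniformly convex for $|\xi|\ge2R$. For large $L$, the functions
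\[
\chi(\xi)\,a(x,\tau(z),\xi)+L\nabla G(\xi)\qquad\text{and}\qquad \chi(\xi)\,b(x,\tau(z),\xi)
\]
satisfy \eqref{ell} and \eqref{lin} over $\Omega'$. They agree with $a$ and $b$ along $u$, so case (i) applies.
\end{proof}

\section{The geometric setting}\label{sec-geom}

\subsection{Geometric logarithmic estimates}

\begin{remark}\label{rem-Mor}
To see that \eqref{Mor} implies \eqref{SL}, consider the set of $v\in C_c^\infty(\Omega')$ with $\|v\|_A\le1$. By \eqref{Mor} with $\epsilon=1$, it is precompact in $L^2$. By \eqref{Mor} with $\epsilon$ arbitrary, it is then precompact in the norm $\|\ln(e+|\xi|)\widehat v\|_{L^2}$. Hence $\ln R\,\|\widehat v\|_{L^2(|\xi|>R)}\to0$ uniformly on this set as $R\to\infty$. Splitting $\widehat{\delta_kv}$ at $|\xi|=t^{-1/2}$ gives \eqref{SL}.
\end{remark}

We will use the following elementary inequality, for intervals $J'\subset J$:
\begin{equation}\label{poin}
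\int_J|V|^2\le2|J|^2\int_J|V'|^2+2\frac{|J|}{|J'|}\int_{J'}|V|^2 .
\end{equation}

\begin{lemma}\label{lem-geom}
Let $X=\diag(1,\dots,1,f)$.
\begin{enumerate}
\item If $n=2$ and $f$ vanishes identically on no horizontal segment, then $X$ admits logarithmic cutoffs.
\item If $f$ is as in Theorem \ref{th-geom}(2) and \eqref{KS} holds, then $X$ satisfies the superlogarithmic estimate.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Take $x_0=0$ and let $\rho>0$ be small. There are $-\rho<c_1<0<c_2<\rho$ with $f(c_i,0)\ne0$. Let $\cU=(-\rho,\rho)\times(-\eta,\eta)$ and $\psi=\psi_1(x_1)\psi_2(x_2)$, where $\psi_1'$ is supported within distance $\eta$ of $\{c_1,c_2\}$. If $\eta$ is small, then $|\nabla_A\psi|\lesssim|f|$.

For $v\in C_c^\infty(\cU)$ we have $\|\nabla(fv)\|_{L^2}\lesssim\|v\|_A$. Hence, for $|k|\le t$ and $t$ small,
\begin{equation}\label{fv}
\|f\,\delta_kv\|_{L^2}\lesssim t\|v\|_A .
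\end{equation}
This handles the part of \eqref{LC} that contains $\nabla_A\psi$.

For the other part, fix a compact neighbourhood of $\overline\cU$ in $\Omega$. By compactness, for each small $r>0$ there is $c_r>0$ such that every horizontal segment of length $r$ in this neighbourhood contains a segment of length $c_r$ on which $|f|\ge c_r$. Divide horizontal lines into segments of length $r$, and apply \eqref{poin} to $\delta_kv$ on each segment. With \eqref{fv} this gives $\|\delta_kv\|_{L^2}\lesssim(r+C_rt)\|v\|_A$. Since $r$ is arbitrary, \eqref{LC} follows.

(2) Differences of step at most $t$ in the first $n-1$ variables are $O(t\|v\|_A)$. Let $k$ be parallel to the last axis, with $|k|\le t$. Apply \eqref{poin} to $\delta_kv$ in the variable $x_1$, with $J=(-r,2r)$ and $J'=(r,2r)$. This gives
\[
\|\delta_kv\|_{L^2}\lesssim r\|\partial_1v\|_{L^2}+\|\delta_kv\|_{L^2(|x_1|>r)}\lesssim\Big(r+\frac t{f(r)}\Big)\|v\|_A .
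\]
Given $\epsilon>0$, take $r=\epsilon/\ln(1/t)$. By \eqref{KS}, $f(r)\ge t^{1/2}$ for small $t$. Then $\ln(1/t)\|\delta_kv\|_{L^2}\lesssim\epsilon\|v\|_A$ for small $t$, which is \eqref{SL}.
\end{proof}

\subsection{Proof of the geometric theorems}

\begin{proof}[Proof of Theorem \ref{th-char}]
Estimate \eqref{SL} implies \eqref{LC} for every cutoff, so the first assertion follows from Theorem \ref{th-abs}(i). In the product case, (c) implies \eqref{SL} for $X$: use (c) for each fixed $x_1$, and use $\partial_1$ for differences in $x_1$. Thus (c) implies (a), and (a) trivially implies (b).

For completeness we prove that (b) implies (c); compare \cite{Mor}. We may assume $0\in I$. Let $\Omega'\Subset\Omega_1\Subset\Omega_0$, and let $\chi\in C_c^\infty(\Omega_1)$ satisfy $0\le\chi\le1$ and $\chi=1$ on $\Omega'$. Let $H\ge0$ be the self-adjoint operator on $L^2(\Omega_1)$ associated with the closure of the form $\|X'\nabla v\|_{L^2}^2$ on $C_c^\infty(\Omega_1)$.

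Fix a small $\epsilon>0$. The weak solutions of $\dv_A\nabla_Au=0$ in $(-\epsilon,\epsilon)\times\Omega_1$ with $\|u\|_A<\infty$ form a Banach space. By (b) and the closed graph theorem, they satisfy
\[
\|\chi u(0,\cdot)\|_{H^1}\le C_\epsilon\|u\|_A .
\]
Let $v\in C_c^\infty(\Omega')$ and $R\ge1$, and put $g=\mathbf 1_{[0,R]}(\sqrt H)v$. The function $u=e^{x_1\sqrt H}g$ is such a solution, and $\|u\|_A\lesssim Re^{\epsilon R}\|v\|_{L^2}$. Also $\|v-g\|_{L^2}\le R^{-1}\|X'\nabla v\|_{L^2}$. Since $v=\chi g+\chi(v-g)$, for $|k|\le t$ we get
\[
\|\delta_kv\|_{L^2}\le C_\epsilon\,tRe^{\epsilon R}\|v\|_{L^2}+2R^{-1}\|X'\nabla v\|_{L^2}.
\]
With $R=\frac1{2\epsilon}\ln\frac1t$ this becomes
\[
\ln\frac1t\;\|\delta_kv\|_{L^2}\le C_\epsilon\,t^{1/2}\Big(\ln\frac1t\Big)^2\|v\|_{L^2}+4\epsilon\|X'\nabla v\|_{L^2}.
\]
As $\epsilon$ is arbitrary, (c) holds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th-geom}]
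In both parts, sufficiency follows from Lemma \ref{lem-geom} and Theorem \ref{th-abs}(i).

Suppose $n=2$ and $f$ vanishes on a segment of the line $x_2=c$. Near the midpoint of the segment, $u=\mathbf 1_{\{x_2>c\}}$ satisfies $\nabla_Au=0$. So it is a discontinuous weak solution of $\dv_A\nabla_Au=0$.

Suppose $n\ge3$ and $X$ is nonlinearly hypoelliptic. Apply Theorem \ref{th-char} in a small cube about the origin, with $x_2$ as the separated variable. Then \eqref{SL} holds in the variables $x_1,x_3,\dots,x_n$. Take $t=\pi f(r)$, let $k$ be the vector of length $t$ along the last axis, and let
\[
v=\eta(x_1/r)\,\eta(x_3)\cdots\eta(x_n)\cos\big(x_n/f(r)\big),
\]
where $\eta\ne0$ is a fixed bump function supported near $0$. For small $r$ we have $\|\delta_kv\|_{L^2}\ge\|v\|_{L^2}$. Since $f(x_1)\le f(r)$ on $\supp v$, we also have $\|v\|_A\lesssim r^{-1}\|v\|_{L^2}$. Thus \eqref{SL} gives $r\ln\frac1{\pi f(r)}\to0$, which is \eqref{KS}.
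\end{proof}

\end{document}
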